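\documentclass[11pt]{amsart}

\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\C{\mathcal{C}}
\def\tb{\mathit{tb}}

\title{The Giroux Correspondence in dimension 3 via nested pages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that two open books supporting the same contact structure on a closed $3$-manifold are related by positive stabilisations and destabilisations. Pages of the two open books are placed disjointly inside a third page. Each of the two resulting comparisons takes place in a tight handlebody, whether or not the manifold is tight, and is settled by the Reidemeister--Singer Theorem and the Bennequin inequality for unknots. The proof uses neither bypass decompositions nor bifurcations of characteristic foliations.
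\end{abstract}

\maketitle

\section{Introduction}

An open book decomposition of a closed oriented $3$-manifold determines a contact structure up to isotopy \cite{TW,Giob}, and every contact structure arises in this way. To define contact invariants by means of open books, one must also know when two open books give the same structure. Giroux's answer is purely topological.

\begin{theorem}[Giroux Correspondence \cite{Giob}]\label{thm:GC}
Two open books on a closed oriented $3$-manifold support isotopic contact structures if and only if, up to isotopy, one is obtained from the other by finitely many positive stabilisations and destabilisations.
\end{theorem}

The hard direction is ``only if''. Giroux outlined an argument by common subdivision of contact cell decompositions; see also \cite{Et} and \cite[Theorem 1.2]{HKM}. According to \cite{BHH}, there is an account in a 2018 thesis of Williams, which we have not seen. Breen, Honda and Huang \cite{BHH} proved a version in all dimensions using parametric convex hypersurface theory. Licata and V\'ertesi \cite{LV} proved the theorem for tight $3$-manifolds by following an isotopy of Heegaard surfaces through a sequence of bypasses. Licata, Scharitzer and V\'ertesi \cite{LSV} extended that method to all contact $3$-manifolds. Their proof, like that of \cite{BHH}, classifies the bypass decompositions of a thickened surface, which requires a case analysis of two-parameter families of characteristic foliations.

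The proof given here needs no such analysis, and it never follows an isotopy through non-convex surfaces. It applies standard convex surface theory to one disc or one arc at a time. All the uniqueness it needs comes from two classical facts about Heegaard splittings.

\subsection{Nested pages}

Given two open books supporting $\xi$, we make their pages $P_0$ and $P_1$ disjoint and attach bands to $P_0\sqcup P_1$ until it becomes a page $S$. It then suffices to compare $S$ with a page $P$ contained in it. This comparison takes place in the exterior of $P$, which is a tight handlebody even if $\xi$ is overtwisted.

The bands of $S\setminus P$ define a Heegaard splitting of this handlebody. By the Reidemeister--Singer Theorem, they can all be removed by a sequence of steps, each inserting or deleting a band with boundary-parallel core. The intermediate surfaces need not be pages, but they can be \emph{refined} to pages by further bands that cut their meridian discs into product discs. We show that the set of stable classes of refinements does not depend on the meridian discs and survives each step. Both statements follow from one observation: in a tight manifold, a band that is cancelled by a product disc is a positive Hopf band (Lemma~\ref{lem:cancel}).

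Several ingredients are borrowed. Enlarging two disjoint Legendrian graphs to a common one, and subdividing discs by Legendrian arcs, belong to Giroux's outline and to \cite{HKM}. Refinement, its name, its independence of the meridian discs, and the use of the Reidemeister--Singer Theorem come from \cite{LV}, which is the closest earlier work. We use a one-sided version of refinement and prove what we need about it. Recognising pages by product discs is due to Gabai \cite{Ga}.

Two things are different here. First, the smaller page is kept fixed while the Heegaard splitting changes, so tightness is never lost. Second, we never compare two convex positions of the same disc or surface. We compare only \emph{disjoint} disc systems, and do so by refining along both at once.

\subsection{Conventions}

The manifold $M$ is closed, connected and oriented. Contact structures are positive and cooriented, and open books are considered up to isotopy. We write $\nu(X)$ for a thin regular neighbourhood of $X$, and we round corners without comment. The letters $P,R,S$ denote compact oriented surfaces in $M$ with no closed components, while $\Sigma$ denotes a closed surface.

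\section{Background}\label{sec:background}

This section collects the standard material used in the proof. Sections~\ref{sec:pages} and~\ref{sec:tunnels} are topological. Section~\ref{sec:convex} lists the facts we need about convex surfaces, and Section~\ref{sec:ob} puts two supporting open books in disjoint position.

\subsection{Pages, bands and product discs}\label{sec:pages}

Given $R\subset M$, let $N_R$ be the neighbourhood $R\times[-1,1]$, and set
\[
\Sigma_R=\partial N_R,\qquad \Gamma_R=\partial R\subset\Sigma_R,\qquad V_R=M\setminus\operatorname{int}N_R .
\]
We call $V_R$ the \emph{exterior} of $R$. A \emph{band} on $R$ is a strip $b\subset V_R$ attached along two arcs of $\Gamma_R$ so that $R\cup b$ is oriented. Its \emph{core} is a properly embedded arc $e\subset V_R$ with ends on $\Gamma_R$, and $N_{R\cup b}=N_R\cup\nu(e)$. A meridian disc of $\nu(e)$ is a \emph{cocore disc} of $b$.

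Let $\Gamma$ be an oriented multicurve dividing a closed surface $\Sigma$ into a positive and a negative region. Let $D$ be a disc with $D\cap\Sigma=\partial D$; we always assume that $\partial D$ is transverse to $\Gamma$. The points of $\partial D\cap\Gamma$ are the \emph{crossings} of $D$. They are even in number, and $D$ is a \emph{product disc} if there are exactly two. To \emph{compress} $(\Sigma,\Gamma)$ along a product disc, compress $\Sigma$ and join the loose ends of $\Gamma$ by an arc across each of the two new discs. For example, a properly embedded arc $c\subset R$ gives a product disc $c\times[-1,1]\subset N_R$, and compressing $(\Sigma_R,\Gamma_R)$ along this disc corresponds to cutting $R$ along $c$.

A \emph{disc system} for a handlebody is a set of disjoint properly embedded discs cutting it into a single ball. The discs in a system are non-separating. The surface $R$ is a page of an open book exactly when $(V_R,\Gamma_R)$ is a product sutured manifold. Equivalently, $V_R$ is a handlebody with a system of product discs, and compressing along these leaves a sphere with connected $\Gamma$ \cite{Ga}. A page determines its open book up to isotopy.

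A \emph{positive stabilisation} of a page $P$ is a plumbing with a positive Hopf band \cite{GG}. That is, it is a surface $P\cup A$, where $A$ is an annulus meeting $P$ in a neighbourhood of a properly embedded arc, the core of $A$ bounds a disc with interior disjoint from $P$, and $A$ gives this core the framing $-1$. Pages are \emph{stably equivalent} if they are related by isotopies and positive (de)stabilisations. We write $[P]$ for the stable class of $P$.

\subsection{Disc systems and tunnel systems}\label{sec:tunnels}

We use two classical facts.
\begin{enumerate}
\item[(H1)] Two disc systems for a handlebody are related by isotopies and disc slides. The same is true of minimal complete disc systems for a compression body; dually, two spines consisting of arcs are related by isotopies and slides of one arc over another. See \cite[Appendix B]{Bo} and \cite[Section 2.4]{Sc}.
\item[(H2)] (Reidemeister--Singer) Two Heegaard splittings of a compact orientable $3$-manifold that partition its boundary in the same way become isotopic after stabilisations. See \cite[Section 7]{Sc}.
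\end{enumerate}
The next two lemmas restate them in the form we need.

\begin{lemma}\label{lem:chain}
Any two disc systems for a handlebody are joined by a finite sequence of disc systems in which consecutive systems are disjoint.
\end{lemma}

\begin{proof}
The system produced by a disc slide can be pushed off the original system. Given an isotopy $\D_t$, a parallel copy of $\D_t$ is disjoint from $\D_s$ for all $s$ near $t$. The lemma follows from compactness and (H1).
\end{proof}

A \emph{tunnel system} in a handlebody $V$ is a finite set $\E$ of disjoint properly embedded arcs whose exterior in $V$ is a handlebody. Isotopies of $\E$ may move the endpoints in $\partial V$. An \emph{insertion} adds to $\E$ an arc that has its ends on $\partial V$ and is boundary-parallel in the exterior of $\E$. A \emph{deletion} is the inverse operation. Both take tunnel systems to tunnel systems.

\begin{lemma}\label{lem:tunnels}
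Any tunnel system in a handlebody $V$ of positive genus can be turned into the empty system by isotopies, insertions and deletions.
\end{lemma}

\begin{proof}
The compression body $\nu(\partial V\cup\E)$ defines a Heegaard splitting of $V$, and an insertion stabilises it. By (H2), after insertions and an isotopy, $\E$ and the empty system become spines of the same compression body. By (H1), it remains to realise a slide of one arc $e$.

Let $Y$ be the exterior of the other arcs, so that the slide drags an end of $e$ along a path in $\partial Y$. Perform this slide on a parallel copy of $e$ instead, along a path missing the ends of $e$, and call the result $e'$. The dragging is an ambient isotopy of $Y$ fixing $e$, so $e$ and $e'$ are parallel in $Y$. Hence we may insert $e'$ and then delete $e$.
\end{proof}

\subsection{Convex surfaces}\label{sec:convex}

Let $\Sigma$ be a closed convex surface in an open set $W\subset M$ on which $\xi$ is tight. Its dividing set $\Gamma$ is oriented as the boundary of the positive region. The following facts are standard; see \cite{Gi,El} and \cite[Section 3]{Ho}. Isotopies of $\Sigma$ below are through convex surfaces in $W$ and carry $\Gamma$ along.

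\begin{enumerate}
\item[(C1)] (Legendrian realisation) Let $C\subset\Sigma$ be a simple closed curve transverse to $\Gamma$ that either meets $\Gamma$ or is non-separating. After an isotopy of $\Sigma$, the curve $C$ is Legendrian, and $\xi$ twists $-\frac12|C\cap\Gamma|$ times along it relative to $\Sigma$.
\item[(C2)] (Tightness) If $\Sigma$ is a sphere, then $\Gamma$ is connected. A Legendrian knot bounding a disc in $W$ has $\tb\le-1$.
\item[(C3)] (Convex discs) Let $D\subset W$ be a disc such that $D\cap\Sigma=\partial D$ is Legendrian, with $2n>0$ crossings. After isotopies of $\Sigma$ and $D$ fixing $\partial D$, the disc is convex, and its dividing set $\Gamma_D$ consists of $n$ arcs whose endpoints alternate with the crossings.
\begin{enumerate}
\item If $n=1$, edge rounding shows that the compression of $(\Sigma,\Gamma)$ along $D$ is a convex surface together with its dividing set.
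\item If $n\ge2$, we may also arrange that $D\setminus\Gamma_D$ contains a Legendrian arc, transverse to $\partial D$, that joins two crossings and cuts off exactly one other crossing. (This arc runs parallel to an outermost arc of $\Gamma_D$; it is the one that bounds a bypass half-disc in \cite{Ho}.)
\end{enumerate}
\end{enumerate}

We also need contact $1$-handles \cite{Gi,Oz}. Since we will count crossings on them, we fix a model.

\begin{lemma}\label{lem:model}
Suppose that $\Sigma_R$ is convex with dividing set $\Gamma_R$. Let $e\subset V_R$ be a Legendrian arc that meets $\Sigma_R$ only at its ends, transversely and on $\Gamma_R$. There are coordinates near $e$ in which
\[
\xi=\ker(dz+x\,dy),\qquad V_R=\{|y|\le1\},\qquad e=\{x=z=0,\ |y|\le1\}.
\]
After a small isotopy of $\Gamma_R$ along the characteristic foliation, the strip
\[
b=\{z=xy\}\cap\nu(e),\qquad\text{where }\nu(e)=\{x^2+z^2\le\epsilon^2,\ |y|\le1\},
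\]
is a band on $R$, and $\Sigma_{R\cup b}$ is convex with dividing set $\Gamma_{R\cup b}$.
\end{lemma}

\begin{proof}
Near $e$, choose a function $y$ with $dy|_e\neq0$ and $V_R=\{|y|\le1\}$. The characteristic foliations of its level sets form a non-singular line field. Choose a function $z$ that is constant along this line field and vanishes on $e$, with $dy\wedge dz\ne0$. Then $\xi=\ker(dz+x\,dy)$ for a function $x$ vanishing on $e$. The contact condition says that $(x,y,z)$ are coordinates.

The contact vector field with Hamiltonian $H$ has $\partial_y$-component $H_x$. For $H=z-xy$ it is $Z=2x\partial_x-y\partial_y+z\partial_z$, which points out of $N_R\cup\nu(e)$ near $e$. Take any contact vector field pointing out of $N_R$ and defining $\Gamma_R$. At each end of $e$, its Hamiltonian and $z-xy$ both vanish, and their $x$-derivatives have the same sign. We can therefore interpolate between them without losing transversality, using a cut-off function of gradient at most $\delta/r$, where $r$ is the distance to the endpoint and $\delta$ is small. This moves $\Gamma_R$ slightly along the characteristic foliation. We obtain a contact vector field that equals $Z$ near $e$ and points out of $N_R\cup\nu(e)$ for small $\epsilon$. Near $e$, its dividing set is cut out by $z=xy$.
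\end{proof}

\subsection{Supporting open books}\label{sec:ob}

The following results are due to Giroux and Torisu \cite{Giob,To}; see also \cite{Et}. The first is the easy direction of Theorem~\ref{thm:GC}.

\begin{enumerate}
\item[(O1)] Positive stabilisation preserves the isotopy class of the supported contact structure.
\item[(O2)] An open book supporting $\xi$ has, after isotopy, a page $P$ such that $\Sigma_P$ is convex with dividing set $\Gamma_P$, the exterior $V_P$ is tight, and $N_P$ is a standard neighbourhood of a Legendrian graph $G$.
\end{enumerate}

The last clause means that $N_P=\{h+t^2\le1\}$ in $(P\times\mathbb R,\ker(dt+\lambda))$. Here $\lambda$ is a Liouville form with skeleton $G$, and its Liouville field $Y$ is gradient-like for a Morse function $h\colon P\to[0,1]$ with $h^{-1}(1)=\partial P$. The contact vector field $-(Y+t\partial_t)$ extends over $M$, and its flow carries $N_P$ into any given neighbourhood of $G$.

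\begin{lemma}\label{lem:disjoint}
Two open books supporting $\xi$ have, after isotopy, pages $P_0$ and $P_1$ such that $N_{P_0}\cap N_{P_1}=\emptyset$, each $\Sigma_{P_i}$ is convex with dividing set $\Gamma_{P_i}$, and $\xi$ is tight on an open neighbourhood $W_i$ of $V_{P_i}$.
\end{lemma}

\begin{proof}
Take pages $P_i$ and graphs $G_i$ as in (O2). Contact vector fields span every tangent space, so by transversality a small contact isotopy of one open book makes $G_0$ and $G_1$ disjoint. Further contact isotopies carry $N_{P_0}$ and $N_{P_1}$ into disjoint neighbourhoods of these graphs. Let $W_i$ be the union of $V_{P_i}$ and an invariant collar of its boundary. The flow of a contact vector field embeds $W_i$ in $V_{P_i}$, so $W_i$ is tight.
\end{proof}

\section{Nested pages and the Giroux Correspondence}\label{sec:main}

Section~\ref{sec:real} contains all the remaining contact geometry. Section~\ref{sec:refine} uses it to study refinements, and Section~\ref{sec:proof} proves the theorem. Until the final proof, $W\subset M$ is a fixed open set on which $\xi$ is tight.

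\subsection{Realisable surfaces}\label{sec:real}

\begin{definition}
A pair $(\Sigma,\Gamma)$ in $W$ is \emph{realisable} if some compactly supported isotopy of $W$ carries $\Sigma$ to a convex surface and $\Gamma$ to its oriented dividing set. A surface $R$ is \emph{realisable} if $V_R\subset W$ and $(\Sigma_R,\Gamma_R)$ is realisable.
\end{definition}

This notion is invariant under isotopy in $W$. To prove a statement about a realisable pair and some auxiliary arc or disc, we may therefore assume that the pair is convex, isotope the arc or disc as convenient, and undo these isotopies at the end.

\begin{lemma}\label{lem:compress}
Let $(\Sigma,\Gamma)$ be realisable, and let $D\subset W$ be a disc with $D\cap\Sigma=\partial D$.
\begin{enumerate}
\item If $\partial D$ is non-separating, then $D$ has a crossing.
\item If $D$ is a product disc, then the compression of $(\Sigma,\Gamma)$ along $D$ is realisable.
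\end{enumerate}
\end{lemma}

\begin{proof}
In both cases, (C1) makes $\partial D$ Legendrian. If there were no crossings, it would have $\tb=0$, contradicting (C2). The second claim is (C3)(a).
\end{proof}

Let $D\subset V_R$ be a properly embedded disc with $2n\ge4$ crossings. To \emph{split} $D$ is to attach to $R$ a band whose core $e$ lies in $D$, in such a way that $D\setminus\nu(e)$ consists of a product disc and a disc with $2n-2$ crossings.

\begin{lemma}\label{lem:bands}
Let $R$ be realisable.
\begin{enumerate}
\item Any properly embedded arc $e\subset V_R$ with ends on $\Gamma_R$ is the core of a band $b$ such that $R\cup b$ is realisable.
\item Any properly embedded disc $D\subset V_R$ with at least four crossings can be split by a band $b$ such that $R\cup b$ is realisable.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $\Sigma_R$ is convex. For (1), isotope $e$ relative to its ends to a Legendrian arc transverse to $\Sigma_R$, and apply Lemma~\ref{lem:model}.

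For (2), let $D$ have $2n$ crossings. Make $\partial D$ Legendrian, take the arc $e$ given by (C3)(b), and apply Lemma~\ref{lem:model} to it. Near the ends of $e$, the curve $\partial D$ is a leaf of the characteristic foliation of $\Sigma_R$, so it lies in $\{z=0\}$. Since $e$ misses $\Gamma_D$, a contact vector field transverse to $D$ is also transverse to $\xi$ along $e$. Thus $TD$ and $\xi$ do not twist relative to each other along $e$, and they agree at its ends. As $\xi$ is tangent to $\{z=0\}$ along $e$, we may isotope $D$, fixing $\partial D\cup e$, to agree with $\{z=0\}$ near $e$.

Now remove $\nu(e)$. The two crossings at the ends of $e$ disappear, and the two pieces of $D$ keep $1$ and $2n-3$ of the old crossings. Near $e$, the new dividing set $\{z=xy\}$ meets $\{z=0\}$ only at $(\pm\epsilon,0,0)$, and does so transversely. Each piece therefore gains exactly one crossing.
\end{proof}

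The next lemma is the source of every stabilisation in the proof.

\begin{lemma}[Cancellation]\label{lem:cancel}
Let $R$ be realisable, and suppose that $V_R$ is a handlebody with a system $\D$ of product discs.
\begin{enumerate}
\item The surface $R$ is a page.
\item Let $c\subset R$ be a properly embedded arc such that $E=c\times[-1,1]$ lies in $W$. Suppose that $\partial E$ meets $\D$ transversely in a single point, lying on $F\in\D$. Let $R'$ be $R$ cut along $c$. Then $R'$ is realisable, $\D\setminus\{F\}$ is a system of product discs for $V_{R'}$, and $R$ is a positive stabilisation of $R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compress}, compressing along $\D$ gives a realisable sphere. Its multicurve is connected by (C2), which proves (1).

For (2), compressing along $E$ shows that $R'$ is realisable. Write $R=R'\cup b$, where $b$ is the band with cocore disc $E$, and let $e$ be the core of $b$. Cutting $V_R$ along $\D\setminus\{F\}$ leaves a solid torus $T$ with meridian disc $F$, and $\partial E$ is a longitude of $T$. Hence $B=T\cup\nu(e)$ is a ball in which $e$ is boundary-parallel. This ball is $V_{R'}$ cut along $\D\setminus\{F\}$, so these discs form a system, and $R'$ is a page by (1). Both $\partial B$ and $\partial T$ are realisable, with multicurves $\Gamma_B$ and $\Gamma_T$ obtained by compression.

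The curve $\Gamma_B$ is connected, so the positive region of $\partial B$ is a disc. Join the ends of $e$ by an arc $a$ in this disc that misses the copies of the discs of $\D$. We may regard $a$ as an arc in $R'$. Let $A$ be the union of $b$ and a neighbourhood of $a$ in $R'$. Since $e$ is boundary-parallel in $B$, the core $e\cup a$ of the annulus $A$ bounds a disc with interior disjoint from $R'$. Let $k$ be the framing that $A$ gives its core. We must show that $k=-1$.

The multicurve $\Gamma_T$ is obtained from $\Gamma_B$ by surgery along $b$. Shrinking the positive disc of $\partial B$ towards $a$ shows that $\Gamma_T$ is isotopic to $\partial A$. So $\Gamma_T$ consists of two parallel unknots on the torus $\partial T$, each meeting $\partial E$ once and having surface framing $k$. This torus is unknotted in a neighbourhood of $B$, with $\partial E$ and $\partial F$ bounding discs on its two sides. Each component of $\Gamma_T$ therefore has intersection number $\pm k$ with $\partial F$. As $F$ is a product disc, $|k|\le1$. On the other hand, (C1) realises a curve on $\partial T$ parallel to $\Gamma_T$ as a Legendrian unknot with $\tb=k$. By (C2), $k\le-1$.
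\end{proof}

\subsection{Refinement}\label{sec:refine}

In this subsection, $R$ is a surface whose exterior is a handlebody contained in $W$. It need not be realisable.

A disc in $V_R$ with $2n>0$ crossings is cut into $n$ product discs by $n-1$ successive splittings. We call this process \emph{tiling} the disc, and we call the product discs its \emph{tiles}. Tiling a product disc does nothing. The bands of a tiling lie in a product neighbourhood of the disc, which we may narrow at will by an isotopy. In particular, tilings of disjoint discs do not interfere with each other.

For each band choose a cocore disc whose boundary misses the crossings, and attach all later bands away from it. This cocore disc meets exactly two tiles, once each. Regard the tiles as vertices and the cocore discs as edges. Each splitting replaces a vertex by two vertices joined by an edge, so \emph{the tiles of a disc form a tree}.

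\begin{definition}
A \emph{refinement} of $R$ along a disc system $\D$ for $V_R$ is a realisable surface $\widetilde R$ obtained from $R$ by tiling every disc of $\D$. We write $\C(R,\D)$ for the set of stable classes of all such refinements.
\end{definition}

Splitting a disc does not change the manifold obtained by cutting along it. The tiles of $\D$ thus form a system of product discs for $V_{\widetilde R}$, and $\widetilde R$ is a page by Lemma~\ref{lem:cancel}. So $\C(R,\D)$ makes sense, although it may be empty. If $\D$ consists of product discs and $R$ is a page, then
\begin{equation}\label{eq:page}
\C(R,\D)\subset\{[R]\},\quad\text{with equality if $R$ is realisable.}
\end{equation}
By Lemmas~\ref{lem:compress}(1) and~\ref{lem:bands}(2), \emph{disjoint non-separating discs in the exterior of a realisable surface can always be tiled so that the result is realisable}.

\begin{lemma}\label{lem:tree}
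Suppose that $V_R$ has a system $\D$ of product discs. Let $S$ be a realisable surface obtained from $R$ in one of the following ways:
\begin{enumerate}
\item[(a)] by tiling some disjoint discs that are disjoint from $\D$;
\item[(b)] by attaching a band $b$ disjoint from $\D$, and then tiling a disc $F\subset V_{R\cup b}$ that is disjoint from $\D$ and meets a cocore disc of $b$ once.
\end{enumerate}
Then $R$ is a realisable page, and $S$ is obtained from it by positive stabilisations.
\end{lemma}

\begin{proof}
Choose a root in each tree of tiles: in case (a) any tile, and in case (b) the tile meeting the cocore disc of $b$. Let $\D^+$ consist of $\D$ and all the tiles, omitting the roots in case (a).

We claim that $\D^+$ is a disc system for $V_S$. Let $B$ be the ball obtained by cutting $V_R$ along $\D$. In case (a), the tiled discs cut $B$ into balls, and regluing these along one tile from each disc gives a ball again. In case (b), drilling out the core of $b$ and cutting along $F$ are cancelling operations, so they turn $B$ into a ball. Tiling $F$ does not change this ball.

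Now apply Lemma~\ref{lem:cancel} repeatedly. In case (b), begin by cancelling $b$ against the root. In both cases the roots are then absent from the disc system, and we work outwards from them. At each step, take an edge of a tree that joins a tile absent from the current system to a tile still in it. The corresponding cocore disc lies in $V_R\subset W$ and meets the current system exactly once. Cutting its band is therefore a positive destabilisation, which preserves realisability and removes that tile from the system. When every new band has been cut, the remaining surface is isotopic to $R$ by an isotopy supported in $W$.
\end{proof}

\begin{proposition}\label{prop:discs}
The set $\C(R,\D)$ does not depend on $\D$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:chain} and symmetry, it suffices to show that $\C(R,\D)\subset\C(R,\D')$ when $\D$ and $\D'$ are disjoint. Let $\widetilde R$ be a refinement along $\D$, with its bands disjoint from $\D'$. Tile $\D'$ in the exterior of $\widetilde R$ to obtain a realisable surface $S$. Let $\widetilde R'$ be the union of $R$ and the bands used to tile $\D'$.

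The tiles of $\D$ form a system of product discs for $V_{\widetilde R}$, and the tiles of $\D'$ form one for $V_{\widetilde R'}$. So Lemma~\ref{lem:tree}(a) applies to both $\widetilde R\subset S$ and $\widetilde R'\subset S$. It shows that $\widetilde R'$ is realisable, hence a refinement along $\D'$, and that $[\widetilde R]=[S]=[\widetilde R']$.
\end{proof}

From now on we write $\C(R)$ for this set.

\begin{proposition}\label{prop:band}
Let $e\subset V_R$ be a boundary-parallel arc with ends on $\Gamma_R$. Then
\[
\C(R)=\bigcup_b\C(R\cup b),
\]
where $b$ ranges over the bands with core $e$.
\end{proposition}

\begin{proof}
Let $\Delta$ be a disc cobounded by $e$ and an arc in $\Sigma_R$. Since $\Delta$ can be shrunk towards a point of $\Sigma_R$, there is a disc system $\D$ for $V_R$ disjoint from it. For any band $b$ with core $e$, the disc $F=\Delta\cap V_{R\cup b}$ meets a cocore disc of $b$ once, and $\D\cup\{F\}$ is a disc system for $V_{R\cup b}$. By Proposition~\ref{prop:discs}, we may compute both sides with these systems.

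Let $S$ be a refinement of $R\cup b$, and let $\widetilde R$ be the union of $R$ and the bands used to tile $\D$. By Lemma~\ref{lem:tree}(b), $\widetilde R$ is a refinement of $R$ and $[\widetilde R]=[S]$.

Conversely, let $\widetilde R$ be a refinement of $R$. Lemma~\ref{lem:bands}(1) gives a band $b$ with core $e$ such that $\widetilde R\cup b$ is realisable. Tile $F$ to obtain a realisable surface $S$. This is a refinement of $R\cup b$, and $[S]=[\widetilde R]$ by Lemma~\ref{lem:tree}(b).
\end{proof}

\subsection{Proof of the Giroux Correspondence}\label{sec:proof}

We first treat a pair of nested pages.

\begin{theorem}\label{thm:nested}
Let $P$ be a page, not a disc, with $V_P\subset W$. Let $S$ be a realisable page obtained by attaching disjoint bands to $P$. Then $S$ and $P$ are stably equivalent.
\end{theorem}

\begin{proof}
For a tunnel system $\E$ in the handlebody $V_P$, put
\[
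\C(\E)=\bigcup_R\C(R),
\]
where $R$ ranges over all surfaces obtained from $P$ by attaching disjoint bands whose cores form a system isotopic to $\E$. This set depends only on the isotopy class of $\E$.

Suppose that $\E\cup\{e\}$ is obtained from $\E$ by an insertion. If $R\cup b$ is one of the surfaces for $\E\cup\{e\}$, with $b$ corresponding to $e$, then $R$ is one of the surfaces for $\E$. Proposition~\ref{prop:band} gives $\C(R\cup b)\subset\C(R)$. Conversely, let $R$ be one of the surfaces for $\E$. Isotope $\E\cup\{e\}$ so that $\E$ consists of the cores of the bands of $R$. Then slide the ends of $e$ in $\partial V_P$, avoiding those bands, until they lie on $\partial P$. Every $R\cup b$ with $b$ a band along $e$ is now one of the surfaces for $\E\cup\{e\}$, and Proposition~\ref{prop:band} gives $\C(R)\subset\C(\E\cup\{e\})$. Hence $\C(\E\cup\{e\})=\C(\E)$.

By Lemma~\ref{lem:tunnels}, $\C(\E)=\C(\emptyset)=\C(P)$ for every tunnel system $\E$. Since $V_S$ is a handlebody, the cores of the bands of $S$ form a tunnel system. Applying \eqref{eq:page} to $S$ and to $P$, we obtain
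\[
[S]\in\C(S)\subset\C(P)\subset\{[P]\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GC}]
One direction is (O1). For the other, isotope the two open books so that they support the same contact structure $\xi$. By (O1), we may stabilise first and assume that their pages are not discs. Choose $P_i$ and $W_i$ as in Lemma~\ref{lem:disjoint}, and put $W=W_0\cap W_1$. Then $P_0\sqcup P_1$ is realisable in $W$.

The exterior of $P_0\sqcup P_1$ is connected, so it has a handle decomposition relative to its whole boundary with no $0$-handles. The cores of the $1$-handles are disjoint arcs whose exterior is a handlebody. Slide their ends onto $\partial P_0\cup\partial P_1$, and attach bands along them by Lemma~\ref{lem:bands}(1). The resulting surface is realisable and its exterior is a handlebody, so it has a refinement $S$. This is a page that contains $P_0\sqcup P_1$ and is realisable in $W$, hence in each $W_i$.

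Fix $i\in\{0,1\}$. The surface $S$ is connected and was built from $P_0\sqcup P_1$ by attaching bands. It therefore has a handle decomposition relative to $P_i$ with only $1$-handles. That is, after shrinking $S$ within itself by an isotopy supported in $W_i$, it is the union of $P_i$ and disjoint bands. Theorem~\ref{thm:nested}, applied in $W_i$, gives $[S]=[P_i]$. Thus $[P_0]=[S]=[P_1]$.
\end{proof}

\end{document}
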